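\documentclass[11pt, a4paper]{article}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setup}[thm]{Set-up}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\FF}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}

\begin{document}

\title{Abelian varieties with a single bad prime.\\
Local Galois groups under restricted ramification.}
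\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article studies the local Galois representations at a prime~$p$ that occur in
abelian varieties over~$\QQ$ with good reduction at all other primes.
We prove that every irreducible representation of the Weil group of~$\QQ_p$ occurs, up to an
unramified twist, and that for any fixed prime $\ell \neq p$ the points of order~$\ell$ on these
abelian varieties generate the whole of~$\Qbar_p$.

Chenevier and Clozel showed by automorphic methods that $\Gal(\Qbar_p/\QQ_p)$ embeds
into the Galois group of the maximal extension of~$\QQ$ unramified outside $p$, $\ell$ and~$\infty$.
We strengthen their theorem: it remains true if the ramification at~$\ell$ is required to have
depth at most $1/(\ell-1)$, and also if the inertia groups at~$\ell$ are required to be elementary
abelian over~$\QQ(\mu_\ell)$. The proofs use explicit cyclic covers of the line
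and no automorphic forms.
\end{abstract}

\section{Introduction}

This article is about number fields that are ramified at very few primes and yet have
arbitrarily large completions at one of them.

Let $S$ be a finite set of primes, let $p \in S$, and let $\QQ_S$ be the maximal extension of~$\QQ$
unramified outside $S$ and~$\infty$. Greenberg asked whether $\QQ_S$ is dense in~$\Qbar_p$, that is,
whether the map $\Gal(\Qbar_p/\QQ_p) \to \Gal(\QQ_S/\QQ)$ is injective. This sharpens a question of
Milne on the order of $\Gal(\QQ_S/\QQ)$; see~\cite{Ch} for the history.
After a partial result of Chenevier~\cite{Ch}, a positive answer was given by Chenevier and
Clozel~\cite{CC} whenever $S$ contains a second prime~$\ell$.
Their number fields are cut out by the $\ell$-adic representations attached to self-dual regular
algebraic automorphic representations of $\mathrm{GL}_{2n}$ with $n \to \infty$, and the
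construction puts no bound on the ramification at~$\ell$.

Two questions remain even in the presence of the second prime. Can the ramification at~$\ell$ be
kept bounded while the completion at~$p$ grows? And is all of~$\Qbar_p$ already visible in abelian
varieties over~$\QQ$ whose only bad prime is~$p$? The automorphic existence theorems do not
apply to the latter, as they produce representations with pairwise distinct Hodge--Tate weights.
We answer both questions affirmatively. An explicit family of curves with good reduction outside~$p$
contains, locally at~$p$, representations induced from arbitrarily large $p$-adic fields
(see Theorem~\ref{thm:curves} and Corollary~\ref{cor:av}). This family and a variant of it give
two different bounds at~$\ell$ (see Theorem~\ref{thm:inj}).
We do not remove the prime~$\ell$ altogether: Greenberg's question for $S=\{p\}$ is not settled here.

The local mechanism that we use is known. A cyclic cover $y^{p^n}=f(x)$ with $n$ large acquires, in
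its stable reduction at~$p$, Artin--Schreier components close to the zeros of~$df/f$.
For Fermat curves this is due to Coleman and McCallum~\cite{CM}. In general it is due to
Lepage (\cite{Lepage}, \S 2), who also placed such a zero at a given point by linear algebra
over~$\QQ_p$, in order to prove resolution of nonsingularities for Mumford curves; see~\cite{MT} for
arbitrary hyperbolic curves. Those works allow arbitrary branch points, or covers whose degree is not
a power of~$p$, and either freedom introduces further bad primes.
What is new here is that the functions $1-x^{p^j}$ alone suffice to prescribe any finite part of
the Taylor expansion of~$\log f$ at a suitable generator of any given $p$-adic field
(see Lemma~\ref{lem:jets}). These functions are defined over~$\QQ$, and their zeros stay distinct modulo
every prime other than~$p$.

\subsection*{Statement of the results}

We fix a prime~$p$ and an embedding $\Qbar \subset \Qbar_p$, and write $|\cdot|$ for the $p$-adic
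absolute value. The absolute Galois group of a field~$F$ is denoted by~$G_F$. For an abelian
variety~$A$ we denote by $A[\ell]$ its group of geometric $\ell$-torsion points and by $V_\ell(A)$ its
rational Tate module. If $L$ is a $p$-adic field with residue field~$k$, then $G_k$-modules are
regarded as unramified $G_L$-modules. Ramification at~$\infty$ is always allowed.

Our geometric result is the following.

\begin{thm}\label{thm:curves}
Let $L$ be a finite extension of $\QQ_p(\mu_p)$ with residue field~$k$. Let $P \in k[u]$ have degree
$e \ge 2$ prime to~$p$, and let $B$ be the Jacobian of the curve $z^p-z=P(u)$ over~$k$.
Then there are integers $n \ge 1$ and $m_0,\dots,m_s \ge 0$ such that the Jacobian $J/\QQ$ of the
smooth projective curve given by
$$ y^{p^n} = \prod_{j=0}^s \bigl(1-x^{p^j}\bigr)^{m_j} $$
has the following properties.
\begin{enumerate}[(a)]
\item $J$ has good reduction at every prime other than~$p$.
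\item For every prime $\ell \neq p$, the $G_{\QQ_p}$-modules $\Ind_{G_L}^{G_{\QQ_p}} B[\ell]$ and
$\Ind_{G_L}^{G_{\QQ_p}} V_\ell(B)$ are subquotients of $J[\ell]$ and $V_\ell(J)$, respectively.
\end{enumerate}
\end{thm}

In particular, having a single bad prime places no restriction on the inertial types that can occur
at that prime.

\begin{cor}\label{cor:av}
\begin{enumerate}[(a)]
\item\label{cor:av:a} For every finite extension $L/\QQ_p$ there is an abelian variety $A/\QQ$ with good reduction
outside~$p$ such that $L \subseteq \QQ_p(A[\ell])$ for all primes $\ell \neq p$.
\item\label{cor:av:b} Let $\ell \neq p$, and let $\rho$ be an irreducible smooth $\Qbar_\ell$-representation of the Weil group
of~$\QQ_p$. Then there is a $\QQ$-simple abelian variety $A/\QQ$ with good reduction outside~$p$ such that an
unramified twist of~$\rho$ is a composition factor of $V_\ell(A) \otimes \Qbar_\ell$.
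\end{enumerate}
\end{cor}

We next describe the two conditions that we impose at the second prime. The first is a bound on the
depth of ramification, of the kind studied by Hajir and Maire~\cite{HM}. The second bounds the exponent of
the inertia groups.

\begin{setup}\label{setup:fields}
Let $\ell \neq p$ be a prime. Consider the finite Galois extensions $F/\QQ$ unramified outside $p$ and~$\ell$.
Let $M_1$ be the compositum of those whose ramification groups at~$\ell$ of upper index greater than
$1/(\ell-1)$ are trivial. Let $M_2$ be the compositum of those for which the inertia groups of
$F(\mu_\ell)/\QQ(\mu_\ell)$ above~$\ell$ are elementary abelian $\ell$-groups.
\end{setup}

\begin{thm}\label{thm:inj}
In Set-up~\ref{setup:fields}, both maps $G_{\QQ_p} \to \Gal(M_1/\QQ)$ and $G_{\QQ_p} \to \Gal(M_2/\QQ)$
are injective.
\end{thm}

Thus, for odd~$p$, there is a Galois extension of~$\QQ$ which is dense in~$\Qbar_p$, is unramified outside $2$
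and~$p$, and has inertia groups of exponent at most~$2$ at the prime~$2$. Either half of the theorem implies the
theorem of Chenevier and Clozel. At finite level we obtain the following statement, which answers Milne's question with
a bounded power of~$\ell$ in the root discriminant.

\begin{cor}\label{cor:disc}
Let $\ell \neq p$ be a prime. Every finite extension $L/\QQ_p$ is a completion of a number field~$F$ whose degree is
divisible by $[L:\QQ_p]$ and whose discriminant is $\pm p^a \ell^b$ with
$b < \frac{\ell}{\ell-1}\,[F:\QQ]$.
\end{cor}

The curves are constructed in Section~\ref{sec:local}. Section~\ref{sec:global} determines their reduction
away from~$p$ and ends with the proofs of the four statements above.

\section{Cyclic covers with a prescribed component}\label{sec:local}

This section takes place entirely at the prime~$p$. We treat two families of curves at once, by means of a
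parameter~$\eta$. The value $\eta=0$ gives the curves of Theorem~\ref{thm:curves}; the other values are needed
for the field~$M_2$.

\begin{setup}\label{setup:local}
Let $\eta \in \Qbar$ be either $0$ or a root of unity of prime order different from~$p$. Let $q>1$ be the least power
of~$p$ with $\eta^q=\eta$, and put $K=\QQ_p(\eta)$. Let $L$ be a finite extension of $K(\mu_p)$, with ring of
integers~$\calO_L$ and residue field~$k$. Let $P \in k[u]$ have degree $e \ge 2$ prime to~$p$, and let $E$ be the
smooth projective curve over~$k$ given by $z^p-z=P(u)$.
\end{setup}

We keep this notation throughout the section. Note that $|1-\eta|=1$, and that $E$ is geometrically connected of
genus $(p-1)(e-1)/2>0$.

\subsection{Components of the stable reduction}

Let $C$ be a smooth projective geometrically connected curve over~$K$. By a {\em component of positive genus}
of~$C$ we mean an absolute value $w=|\cdot|_w$ on $\Qbar_p(C)$, extending that of~$\Qbar_p$, whose residue field is the
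function field of a smooth projective curve $C_w$ of positive genus over~$\Fbar_p$.
The group $G_K$ acts on $\Qbar_p(C)$ and permutes these absolute values. The stabiliser $G_w$ of~$w$ acts on the
residue field, and so on the \'etale cohomology of~$C_w$. We recall a standard consequence of the stable
reduction theorem.

\begin{prop}\label{prop:stable}
Let $C$ have genus at least~$2$, and let $w$ be a component of positive genus of~$C$. Let $\Lambda$ be $\FF_\ell$ or
$\QQ_\ell$ with $\ell \neq p$. Then $G_w$ is open in~$G_K$, and $\Ind_{G_w}^{G_K} H^1(C_w,\Lambda)$ is a subquotient of
the $G_K$-module $H^1(C_{\Qbar_p},\Lambda)$.
\end{prop}

\begin{proof}
By \cite{DM} the curve has a unique stable model over the valuation ring of~$\Qbar_p$. By uniqueness $G_K$ acts
on this model, on its special fibre~$Y$, and on the normalisation $\nu:\widetilde{Y} \to Y$.
Each irreducible component of~$Y$ defines a point of the Berkovich curve of~$C$ over the completion of~$\Qbar_p$.
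The complement of these finitely many points is a disjoint union of open discs and open annuli, and in a disc or an annulus
no residue field has positive genus (see \cite{Lepage}, \S 1). Hence $w$ and its conjugates belong to
irreducible components of~$Y$. In particular $G_w$ is open, and the curves $C_{\sigma w}$ with $\sigma \in G_K/G_w$
are distinct connected components of~$\widetilde{Y}$. The sum of their first cohomology groups is a $G_K$-stable direct
summand of $H^1(\widetilde{Y},\Lambda)$ isomorphic to $\Ind_{G_w}^{G_K} H^1(C_w,\Lambda)$.

It remains to consider the $G_K$-equivariant maps
$$ H^1(C_{\Qbar_p},\Lambda) \longleftarrow H^1(Y,\Lambda) \longrightarrow H^1(\widetilde{Y},\Lambda). $$
The left one is injective, because $Y$ is reduced and so the specialisation map on fundamental groups is
surjective (\cite{SGA1}, Expos\'e~X, \S 2). The right one is surjective, because the cokernel of
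$\Lambda \to \nu_*\Lambda$ is supported on finitely many points.
\end{proof}

\subsection{Logarithms with prescribed Taylor coefficients}

Choose $\beta \in \calO_L$ with $L=\QQ_p(\beta)$, and put
$$ \alpha = p^2 \exp(p^2\beta) \in L. $$
Then $|\alpha|=|p|^2$. Since $\beta = p^{-2}\log(\alpha/p^2)$, we also have $L=\QQ_p(\alpha)$.
For $j \ge 0$ we define
$$ \varphi_j(x) = \log \frac{1-x^{q^j}}{1-\eta x^{q^j}} = -\sum_{i \ge 1} \frac{1-\eta^i}{i}\, x^{iq^j} \in K[[x]]. $$
The $p$-adic valuation of an integer $i \ge 1$ is at most $i-1$. Therefore
\begin{equation}\label{eq:size}
|\varphi_j(x)| \le |p|^{2q^j} \le |p|^2 \qquad \text{for all } x \in \Qbar_p \text{ with } |x| \le |p|^2 .
\end{equation}
If $\varphi$ is a $\QQ_p$-linear combination of the~$\varphi_j$, we write $\varphi(\alpha+t)=\sum_{d \ge 0} c_d t^d$ and put
$$ T(\varphi) = (c_0,\dots,c_e) \in L^{e+1}. $$

\begin{lem}\label{lem:jets}
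The vectors $T(\varphi_j)$, $j \ge 0$, span $L^{e+1}$ as a $\QQ_p$-vector space.
\end{lem}

\begin{proof}
Let $D = x\frac{d}{dx}$. The vector $\bigl((D^d\varphi)(\alpha)\bigr)_{0 \le d \le e}$ is the image of $T(\varphi)$ under a
fixed triangular matrix over~$L$ with diagonal entries $d!\,\alpha^d$. So it is enough to show that the vectors
$\bigl((D^d\varphi_j)(\alpha)\bigr)_{0 \le d \le e}$ span. Writing $N=q^j$, we have
$$ (D^d\varphi_j)(\alpha) = -N^d \sum_{i \ge 1} (1-\eta^i)\, i^{d-1} \alpha^{iN}. $$
For $i \ge 2$ the $i$-th term has valuation at least $2iN-(i-1) \ge 3N$. As $|1-\eta|=1$, it follows that
\begin{equation}\label{eq:leading}
(D^d\varphi_j)(\alpha) = (\eta-1)\, p^{2N} \bigl( N^d \exp(p^2\beta N) + \varepsilon_{d,j} \bigr)
\qquad\text{with } |\varepsilon_{d,j}| \le |p|^N .
\end{equation}

Suppose that a $\QQ_p$-linear form on $L^{e+1}$ vanishes on all these vectors. We can write it as
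$(v_d)_d \mapsto \sum_d \Tr_{L/\QQ_p}\bigl(\gamma_d v_d/(\eta-1)\bigr)$ with $\gamma_0,\dots,\gamma_e \in L$. Consider the power series
$$ \Phi(X) = \sum_{\tau} \Bigl( \sum_{d=0}^e \tau(\gamma_d) X^d \Bigr) \exp\bigl(p^2\tau(\beta) X\bigr), $$
where $\tau$ runs through the $\QQ_p$-embeddings of $L$ into~$\Qbar_p$. It converges on the closed unit disc, and
\eqref{eq:leading} gives
$$ |\Phi(q^j)| \le |p|^{q^j} \max_d |\gamma_d| \qquad \text{for all } j \ge 0. $$
If $\Phi$ were nonzero, with lowest term $cX^m$, then we would have $|\Phi(q^j)|=|c|\,|q|^{jm}$ for all large~$j$.
This contradicts the bound, since $q^j$ grows faster than any linear function of~$j$. Hence $\Phi=0$.
The numbers $p^2\tau(\beta)$ are pairwise distinct, and in characteristic zero formal exponentials with distinct exponents
are linearly independent over the polynomial ring. So all $\gamma_d$ vanish.
\end{proof}

\subsection{Construction of the covers}

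\begin{defi}\label{defi:type}
A {\em curve of type~$\eta$} is the smooth projective curve $C$ over $\QQ(\eta)$ given by an equation
$$ y^{p^n} = f(x) := \frac{h(x)}{h(\eta x)}, \qquad h(x) = \prod_{j=0}^s \bigl(1-x^{q^j}\bigr)^{m_j}, $$
with integers $n \ge 1$ and $m_0,\dots,m_s \ge 0$ such that $m_s=1$ and $q^s \ge 12$.
\end{defi}

For $\eta=0$ we have $q=p$ and $f=h$. In all cases $f$ has a simple zero at each of the $q^s-q^{s-1} \ge 6$ elements of
$\mu_{q^s} \setminus \mu_{q^{s-1}}$. The map $x:C \to \PP^1$ is totally ramified there, so $C$ is geometrically connected.
By the Riemann--Hurwitz formula its genus is at least~$2$.

The next proposition is the main step. The passage to an Artin--Schreier equation in its proof follows
\cite{Lepage}, \S 2.2; in addition we keep track of the Galois action.

\begin{prop}\label{prop:component}
In Set-up~\ref{setup:local} there are a curve $C$ of type~$\eta$ and a component of positive genus $w$ of~$C_K$ such that
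$G_w=G_L$, and such that $C_w$ is $G_L$-equivariantly isomorphic to $E \times_k \Fbar_p$.
\end{prop}

\begin{proof}
{\em Choice of the exponents.}
By Lemma~\ref{lem:jets} there are integers $b,s_0 \ge 0$ with
$$ p^b \calO_L^{e+1} \subseteq \sum_{j=0}^{s_0} \ZZ_p\, T(\varphi_j). $$
Choose an integer $r \ge b+2e+2$ such that $|p|^r < |\alpha-\alpha'|$ for every $\QQ_p$-conjugate $\alpha' \neq \alpha$ of~$\alpha$,
and put $n=b+er$. As $\mu_p \subset L$, there is $\pi \in L$ with $\pi^{p-1}=-p$; note that $|\pi| \ge |p|$.
Lift $P$ to a polynomial $\widetilde{P}=\sum_{d=0}^e P_d u^d \in \calO_L[u]$. For $0 \le d \le e$ the element
$-p^{n-dr}\pi P_d$ lies in $p^b\calO_L$. So there are $a_0,\dots,a_{s_0} \in \ZZ_p$ such that
$\varphi=\sum_j a_j\varphi_j$ has Taylor coefficients
$$ c_d = -p^{n-dr}\pi P_d \qquad (0 \le d \le e) $$
at~$\alpha$. By \eqref{eq:size} and Cauchy's estimate, $|c_d| \le |p|^{2-2d}$ for all~$d$. For $d>e$ this gives
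\begin{equation}\label{eq:tail}
|c_d\, p^{rd}| \le |p|^{2+(r-2)(e+1)} \le |p|^{n+2},
\end{equation}
the second inequality being the condition $r \ge b+2e+2$.

For $j \le s_0$ choose integers $m_j \ge 0$ with $m_j \equiv a_j \pmod{p^n}$. Choose $s>s_0$ with $q^s \ge \max(12,n)$, and put
$m_s=1$ and $m_j=0$ for $s_0<j<s$. These data define a curve $C:y^{p^n}=f(x)$ of type~$\eta$.

\medskip
{\em Extraction of a root.}
Put $\psi=\sum_{j=0}^s m_j\varphi_j$. On the disc $|x| \le |p|^2$ we have $f=\exp(\psi)$, because $\eta^q=\eta$, and
$|\psi-\varphi| \le |p|^{n+2}$ by~\eqref{eq:size}. Substitute $x=\alpha+p^r u$ and work in the Tate algebra $L\langle u\rangle$
with its Gauss norm~$\|\cdot\|$. Since $|p|^{n+2}<|p^n\pi|$, the choice of~$\varphi$ and \eqref{eq:tail} give
$$ p^{1-n}\psi = -p\pi\,\bigl(\widetilde{P}(u)+\delta_1\bigr) \qquad\text{with } \|\delta_1\|<1. $$
For $i \ge 2$ we have $|(p\pi)^i/i!|<|p\pi|$, and these numbers tend to~$0$. Hence $g=\exp(p^{1-n}\psi)$ exists in
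$L\langle u\rangle$ and satisfies
\begin{equation}\label{eq:g}
g^{p^{n-1}} = f(\alpha+p^r u), \qquad g = 1-p\pi\,\bigl(\widetilde{P}(u)+\delta_2\bigr) \quad\text{with } \|\delta_2\|<1.
\end{equation}

\medskip
{\em The component.}
Let $\calF$ be the completion of $\Qbar_p(u)$ for the Gauss norm. It contains $L\langle u\rangle$ and has residue field
$\Fbar_p(u)$. Since $\pi^p=-p\pi$, we have
$$ (1+\pi z)^p = 1-p\pi\,\bigl(z^p-z-\pi H(z)\bigr) $$
for a polynomial $H \in \ZZ[\pi][z]$ of degree less than~$p$. So the substitution $Y=1+\pi z$ turns the equation $Y^p=g$ into
$$ z^p-z-\pi H(z) = \widetilde{P}(u)+\delta_2 . $$
This equation is monic over the valuation ring of~$\calF$. Its reduction $z^p-z=P(u)$ is irreducible over $\Fbar_p(u)$,
because $p \nmid e$. Therefore $\calF'=\calF[Y]/(Y^p-g)$ is a field, the absolute value of~$\calF$ extends uniquely to it, and
its residue field is the function field of $E \times_k \Fbar_p$, generated over $\Fbar_p$ by the classes of $u$ and~$z$.

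By \eqref{eq:g} there is a $\Qbar_p$-embedding $\Qbar_p(C) \to \calF'$ with $x \mapsto \alpha+p^r u$ and $y \mapsto Y$. Let $w$ be the
absolute value that it induces on $\Qbar_p(C)$. The image contains $u$ and~$z$, so $w$ has the same residue field as~$\calF'$.
Thus $w$ is a component of positive genus with $C_w = E \times_k \Fbar_p$.

\medskip
{\em The Galois action.}
The group $G_L$ acts isometrically on~$\calF$ and fixes $L\langle u\rangle$ pointwise. In particular it fixes~$g$, so its action
extends to~$\calF'$ with $Y$ fixed. The extended action is isometric, and the embedding of $\Qbar_p(C)$ is equivariant because
$\alpha \in L$. Hence $G_L$ stabilises~$w$. It fixes $u$ and $z=(Y-1)/\pi$, so it acts on $E \times_k \Fbar_p$ through the second factor.

Conversely, let $\sigma \in G_K$ stabilise~$w$. From $|x-\alpha|_w=|p|^r$ we get $|x-\sigma\alpha|_w=|p|^r$, and therefore
$|\alpha-\sigma\alpha| \le |p|^r$. By the choice of~$r$ this forces $\sigma\alpha=\alpha$, that is, $\sigma \in G_L$.
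\end{proof}

\begin{cor}\label{cor:induced}
Let $C$ be as in Proposition~\ref{prop:component}, and let $J$ and $B$ be the Jacobians of $C$ and~$E$. For every prime
$\ell \neq p$, the $G_K$-modules $\Ind_{G_L}^{G_K} B[\ell]$ and $\Ind_{G_L}^{G_K} V_\ell(B)$ are subquotients of $J[\ell]$ and
$V_\ell(J)$, respectively. Moreover $L \subseteq K(J[\ell])$.
\end{cor}

\begin{proof}
The first assertion follows from Propositions \ref{prop:stable} and~\ref{prop:component} by passing to duals.
The module $\Ind_{G_L}^{G_K} B[\ell]$ is a direct sum of nonzero subspaces which $G_K$ permutes as it permutes $G_K/G_L$.
An element of~$G_K$ acting trivially on $J[\ell]$ preserves each of them, and so lies in~$G_L$.
\end{proof}

\section{Ramification away from $p$}\label{sec:global}

We now determine the reduction of a curve of type~$\eta$ at the primes not above~$p$, and then prove the results of the
introduction.

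\subsection{Reduction of the covers}

At these primes the cover is tame, and the following familiar form of Abhyankar's lemma applies.

\begin{lem}\label{lem:tame}
Let $\calO$ be a complete discrete valuation ring of characteristic zero whose residue field is algebraically closed of
characteristic different from~$p$. Let $\calX$ be a regular semistable model of~$\PP^1$ over~$\calO$. Let $f$ be a rational
function whose divisor on~$\calX$ is supported on pairwise disjoint sections in the smooth locus, and let $\calC$ be the normalisation
of~$\calX$ in the cover $y^{p^n}=f$. Then $\calC$ is semistable, and it is smooth if $\calX$ is smooth. If $Z$ is an irreducible
component of the special fibre of~$\calX$, then the function field of any component of the special fibre of~$\calC$ above~$Z$ is
generated over that of~$Z$ by a $p^n$-th root of~$f|_Z$.
\end{lem}

\begin{proof}
Outside the sections $f$ is an invertible function, so there the equation $y^{p^n}=f$ defines a finite \'etale cover, which
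coincides with~$\calC$. This open set contains all nodes and all generic points of the special fibre.
Near a point of a section we have $f=\epsilon\, t^M$, where $t$ is a local equation of the section and $\epsilon$ is a unit.
\'Etale locally $\epsilon$ is a $p^n$-th power. Then $\calC$ is a disjoint union of $d=\gcd(M,p^n)$ copies of the cover
$t=t_1^{p^n/d}$, which is smooth over~$\calO$.
\end{proof}

\begin{prop}\label{prop:reduction}
Let $J$ be the Jacobian of a curve of type~$\eta$.
\begin{enumerate}[(a)]
\item\label{prop:reduction:a} If $\eta=0$, then $J/\QQ$ has good reduction outside~$p$.
\item\label{prop:reduction:b} If $\eta$ has prime order~$\ell$, then $J/\QQ(\mu_\ell)$ has good reduction at the primes not dividing~$p\ell$,
and the inertia groups of $\QQ(\mu_\ell,J[\ell])/\QQ(\mu_\ell)$ above~$\ell$ are elementary abelian $\ell$-groups.
\end{enumerate}
\end{prop}

\begin{proof}
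We use the notation of Definition~\ref{defi:type}. For a prime $\mathfrak{q} \nmid p$ of $\QQ(\eta)$, let $\calO$ be the ring of integers
of the completed maximal unramified extension of $\QQ(\eta)_{\mathfrak{q}}$. It contains~$\mu_{q^s}$, and these roots of unity have
distinct reductions.

Suppose first that $\eta=0$, or that $\eta$ has order $\ell$ and $\mathfrak{q} \nmid \ell$. The polynomials $h(x)$ and $h(\eta x)$ have
integral coefficients and constant term~$1$, so the divisor of~$f$ on $\PP^1_{\calO}$ has no vertical part. Its zeros and poles
lie among $\infty$ and the roots of unity of order prime to~$\mathfrak{q}$, and these give pairwise disjoint sections.
By Lemma~\ref{lem:tame} the curve has a smooth model over~$\calO$. By the criterion of N\'eron--Ogg--Shafarevich~\cite{ST},
$J$ has good reduction at~$\mathfrak{q}$.

Now let $\eta$ have order $\ell$ and let $\mathfrak{q} \mid \ell$. Then $1-\eta$ is a uniformiser of~$\calO$. If $M_\zeta$ denotes the order of
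vanishing of $h$ at~$\zeta$, we have
$$ f = \prod_{\zeta \in \mu_{q^s}} \Bigl( \frac{x-\zeta}{\eta x-\zeta} \Bigr)^{M_\zeta}. $$
Let $\calX$ be the blow-up of $\PP^1_{\calO}$ in the reductions of all $\zeta \in \mu_{q^s}$. It is regular and semistable.
The exceptional line $Z_\zeta$ has the coordinate $v$ given by $x=\zeta+(1-\eta)v$, and its node is at $v=\infty$.
The sections $x=\zeta$ and $x=\eta^{-1}\zeta$ meet $Z_\zeta$ in the distinct smooth points $v=0$ and $v=\overline{\zeta}$. Moreover
$$ \frac{x-\zeta}{\eta x-\zeta} = \frac{v}{\eta v-\zeta}. $$
Hence $f$ restricts to $\bigl(v/(v-\overline{\zeta})\bigr)^{M_\zeta}$ on~$Z_\zeta$, and to the constant~$1$ on the remaining component.
In particular its divisor has no vertical part, and Lemma~\ref{lem:tame} applies. Adjoining a root of a power of a coordinate to a
rational function field over an algebraically closed field gives a rational function field. So the curve has a semistable model
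over~$\calO$ all of whose components are rational.

It follows that $J$ has split purely toric reduction over~$\calO$ (\cite{BLR}, Chapter~9). Over the fraction field of~$\calO$ it is
therefore the rigid analytic quotient of a split torus by a lattice~$\Gamma$ of rational points (see~\cite{BL}). This gives an exact sequence
$$ 0 \longrightarrow \mu_\ell^{\dim J} \longrightarrow J[\ell] \longrightarrow \Gamma/\ell\Gamma \longrightarrow 0 $$
of modules for the inertia group at~$\mathfrak{q}$. That group acts trivially on both outer terms. Hence it acts on $J[\ell]$ through a
subgroup of $\mathrm{Hom}(\Gamma/\ell\Gamma,\mu_\ell^{\dim J})$, which is elementary abelian.
\end{proof}

For the field $M_1$ we shall use Fontaine's ramification bound, in the following special case of Th\'eor\`eme~A of~\cite{Fontaine}
and its corollary.

\begin{thm}[Fontaine]\label{thm:Fontaine}
Let $A$ be an abelian variety over~$\QQ_\ell$ with good reduction. Then the ramification groups of $\QQ_\ell(A[\ell])/\QQ_\ell$ of upper
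index greater than $1/(\ell-1)$ are trivial. The different of this extension has valuation less than $\ell/(\ell-1)$, where the valuation
of~$\ell$ is~$1$.
\end{thm}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Take $\eta=0$ in Set-up~\ref{setup:local}, so that $K=\QQ_p$ and $q=p$. The curve of Proposition~\ref{prop:component} has the required
shape. Property~(a) is Proposition~\ref{prop:reduction}(\ref{prop:reduction:a}), and property~(b) is Corollary~\ref{cor:induced}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:av}]
In both parts we use Theorem~\ref{thm:curves} with $P=u^{p+1}$.
For (\ref{cor:av:a}), enlarge $L$ so that it contains~$\mu_p$ and take $A=J$; the inclusion is the last assertion of
Corollary~\ref{cor:induced}.

For (\ref{cor:av:b}), recall that some unramified twist of~$\rho$ has finite image (\cite{Tate}, (2.2.1)). So we may assume that $\rho$
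factors through $\Gal(L/\QQ_p)$ for a finite Galois extension $L$ containing~$\mu_p$. The Weil group $W_L$ acts on
$V_\ell(B) \otimes \Qbar_\ell$ through the powers of a Frobenius element, so this space contains an unramified character~$\theta$ of~$W_L$.
Extend $\theta$ to an unramified character $\widetilde{\theta}$ of~$W_{\QQ_p}$. Then
$$ \Ind_{W_L}^{W_{\QQ_p}} \theta \;\cong\; \widetilde{\theta} \otimes \Qbar_\ell[\Gal(L/\QQ_p)] $$
contains $\widetilde{\theta} \otimes \rho$, and it is a subquotient of $V_\ell(J) \otimes \Qbar_\ell$. Being irreducible,
$\widetilde{\theta} \otimes \rho$ is a composition factor of $V_\ell(A) \otimes \Qbar_\ell$ for some $\QQ$-simple isogeny factor $A$ of~$J$.
This factor has good reduction wherever $J$ has.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Let $\sigma \in G_{\QQ_p}$ act trivially on~$M_1$. Given a finite extension $L/\QQ_p$, take $A$ as in
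Corollary~\ref{cor:av}(\ref{cor:av:a}). The field $\QQ(A[\ell])$ is unramified outside $p$ and~$\ell$, and by Theorem~\ref{thm:Fontaine} it
lies in~$M_1$. So $\sigma$ acts trivially on $\QQ_p(A[\ell])$, which contains~$L$. As $L$ is arbitrary, $\sigma=1$.

Now let $\sigma \in G_{\QQ_p}$ act trivially on~$M_2$, and let $\eta$ be a primitive $\ell$-th root of unity. Since $\eta \in M_2$, we have
$\sigma \in G_K$ for $K=\QQ_p(\eta)$. Let $L$ be any finite extension of $K(\mu_p)$, and let $J/\QQ(\mu_\ell)$ be the Jacobian given by
Corollary~\ref{cor:induced} for $P=u^{p+1}$. By Proposition~\ref{prop:reduction}(\ref{prop:reduction:b}), the Galois extension
$\QQ(\mu_\ell,J[\ell])/\QQ(\mu_\ell)$ is unramified outside $p\ell$ and its inertia groups above~$\ell$ are elementary abelian $\ell$-groups.
These two properties pass to the conjugates of this extension under~$G_\QQ$. They also pass to the compositum of the conjugates, since an
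inertia group of a compositum embeds into the product of the inertia groups of the factors. That compositum is Galois over~$\QQ$, so it lies
in~$M_2$. Hence $\sigma$ acts trivially on $K(J[\ell])$, which contains~$L$. Again $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
Take $A$ as in Corollary~\ref{cor:av}(\ref{cor:av:a}) and put $M=\QQ(A[\ell])$. The decomposition group of $M/\QQ$ at our place above~$p$ is
$\Delta=\Gal(\QQ_p(A[\ell])/\QQ_p)$. Let $F \subseteq M$ be the fixed field of its subgroup $\Delta'=\Gal(\QQ_p(A[\ell])/L)$.
The completion of~$F$ at that place is~$L$, and $[F:\QQ]$ is divisible by $[\Delta:\Delta']=[L:\QQ_p]$. Only $p$ and $\ell$ can ramify in~$F$.
The exponent of~$\ell$ in the root discriminant of~$F$ is at most the corresponding exponent for~$M$, and the latter is less than
$\ell/(\ell-1)$ by Theorem~\ref{thm:Fontaine}.
\end{proof}

\end{document}
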